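\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Op}{\operatorname{Op}}

\title[Absolutely continuous spectra for all couplings]{Absolutely continuous spectra of multidimensional quasi-periodic operators for all couplings and all phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the discrete Schr\"odinger operator on $\ell^2(\Z^d)$, $d\geq2$, with potential $v(\theta+An)$, and the operator on $\ell^2(\Z^{d+1})$ with the same potential placed on a hyperplane. We construct a dense set of rationally independent frequencies $A$ with the following property. For every real trigonometric polynomial $v$ and every phase $\theta$, the first operator has purely absolutely continuous spectrum, and the second has purely absolutely continuous spectrum outside the spectrum of the free Laplacian. No smallness is assumed. In particular the result covers the multidimensional almost Mathieu operator at arbitrarily large coupling.
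\end{abstract}
\maketitle

\section{Introduction}

This paper concerns quasi-periodic Schr\"odinger operators in dimension two and higher, with a potential that lives on the whole lattice or on a hyperplane. Let $d,b\geq1$ and $\T=\R/\Z$. For integer vectors, $|\cdot|$ is the $\ell^1$ norm. Take a real function $v$ on $\T^b$, a frequency matrix $A\in\T^{b\times d}$ and a phase $\theta\in\T^b$. The bulk operator on $\ell^2(\Z^d)$ is
\begin{equation}\label{bulk}
(H^{\rm b}_{v,A,\theta}\psi)_n=\sum_{|n'-n|=1}\psi_{n'}+v(\theta+An)\psi_n,
\end{equation}
and the surface operator on $\ell^2(\Z^d\times\Z)$ is
\begin{equation}\label{surf}
(H^{\rm s}_{v,A,\theta}\psi)_{(n,x)}=\sum_{|n'-n|+|x'-x|=1}\psi_{(n',x')}+\delta(x)v(\theta+An)\psi_{(n,x)}.
\end{equation}
The coupling constant is part of $v$. We call $A$ rationally independent if $\sum K_{ij}A_{ij}\notin\Z$ for every nonzero integer matrix $K$. With $c_d=2(d+1)$, the free Laplacian on $\Z^{d+1}$ has spectrum $[-c_d,c_d]$.

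We begin with two known results. The first is about the surface Maryland model.

\begin{theorem}[\cite{KP,Liu}]\label{known1}
Let $b=1$ and $v=\lambda\tan\pi(\cdot)$ with $\lambda\ne0$, and let $\theta$ be such that the potential is finite. If $A$ is Diophantine, the spectrum of $H^{\rm s}_{v,A,\theta}$ outside $[-c_d,c_d]$ is pure point. If $d=1$, it is singular for every irrational $A$.
\end{theorem}

\begin{theorem}[\cite{Her,LS}]\label{known2}
Let $d=1$ and let $v$ be a nonconstant trigonometric polynomial. There is $\lambda_0(v)$ such that, for $|\lambda|>\lambda_0(v)$, the operator $H^{\rm b}_{\lambda v,A,\theta}$ has no absolutely continuous spectrum for any rationally independent $A$ and any $\theta$.
\end{theorem}

In these one-dimensional situations, Liouville frequencies may turn point spectrum into singular continuous spectrum, but never into absolutely continuous spectrum. Liu \cite{Liu} records the expectation that the same holds for the surface Maryland model in every dimension. The question is not tied to a solvable model. Localization for \eqref{bulk} at large coupling is known in all dimensions, for various classes of potentials and typical frequencies \cite{CD,BGS,Bou07,JLS}. Does a strong quasi-periodic potential rule out absolutely continuous spectrum for \emph{all} rationally independent frequencies when $d\geq2$?

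Our first result says that it does not. There are frequencies at which no trigonometric polynomial, however large, produces any singular spectrum.

\begin{theorem}\label{main1}
Let $d\geq2$ and $b\geq1$. There is a set $\mathcal A\subset\T^{b\times d}$ of rationally independent matrices, uncountable in every nonempty open set, such that $H^{\rm b}_{v,A,\theta}$ has purely absolutely continuous spectrum for every $A\in\mathcal A$, every real trigonometric polynomial $v$ and every $\theta$.
\end{theorem}

For example, take the multidimensional almost Mathieu operator $\Delta+2\lambda\cos2\pi(\theta+\alpha\cdot n)$. For Diophantine $\alpha$ and large $\lambda$ it has pure point spectrum for almost every $\theta$ \cite{CD,JK}. For $\alpha\in\mathcal A$ it has purely absolutely continuous spectrum for all $\lambda$ and all $\theta$.

Our second result is the analogue for surface states.

\begin{theorem}\label{main2}
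The set $\mathcal A$ can be chosen so that, for the same $A$, $v$ and $\theta$, the spectrum of $H^{\rm s}_{v,A,\theta}$ in $\R\setminus[-c_d,c_d]$ is also purely absolutely continuous.
\end{theorem}

This part of the spectrum is nonempty when $\|v\|_\infty>c_d$, as one sees from the diagonal matrix elements. If the frequencies are allowed to depend on $v$, we can go beyond trigonometric polynomials.

\begin{theorem}\label{main3}
Let $d\geq2$. Let $\mathcal F$ be a Banach space of real functions, continuously embedded in $C(\T^b)$, which contains the trigonometric polynomials as a dense subset. For every $v$ in a dense $G_\delta$ subset of $\mathcal F$ there is a dense set of rationally independent $A$ for which the conclusions of Theorems \ref{main1} and \ref{main2} hold for $\lambda v$, for all $\lambda\in\R$ and all $\theta$.
\end{theorem}

One may take $\mathcal F=C^r(\T^b)$, or the functions analytic in a given strip and continuous up to its boundary.

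\begin{remark}
By Theorem \ref{known2}, the condition $d\geq2$ in Theorem \ref{main1} is sharp. Our frequencies are limits of very rapidly converging sequences of rational ones, and we give no explicit arithmetic condition. We do not treat every analytic $v$, unbounded $v$, the half-space, or the energies in $[-c_d,c_d]$ for the surface operator.
\end{remark}

The published results on absolutely continuous spectrum of multidimensional quasi-periodic bulk operators that we know of are perturbative; see \cite{Kr13} for the lattice and \cite{KPS} for high energies in the continuum. Bourgain \cite{Bou02} showed that nonperturbative one-dimensional results can fail when there are two frequencies. Absolute continuity has been obtained by periodic approximation for the subcritical almost Mathieu operator \cite{AD} and for limit-periodic operators \cite{Kr11}. In the latter case the approximants converge in norm, which ours do not. Frequencies that resonate in successively different directions go back to Yoccoz \cite{Yoc}. They were used to construct analytic flows that are mixing \cite{Fay} or have Lebesgue spectrum \cite{AFK}.

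The proofs rest on a continuity theorem, stated in \S2: when the frequency approaches a rational point along a rational line, through suitable rationals, the spectral measures converge in \emph{total variation}. As in the study of Harper's equation near rational flux \cite{HS}, the distance $\hbar$ to the rational point is a semiclassical parameter. We prove the continuity theorem in three steps. In \S3 we show that almost no classical trajectory returns to its starting point. This resembles the non-looping condition of \cite{SZ}, and we verify it by a classical counterpart of Thomas' complex quasi-momentum argument \cite{Tho}. In \S4 we deduce decay of the return amplitude up to times of order $1/\hbar$. In \S5 a sum rule shows that later times hardly affect the spectral measure. The frequencies are constructed in \S6.

\section{Dimension reduction near a rational frequency}

We treat the two operators together. In the bulk case let $\mathcal K=\C$, $L=0$, $o=1$ and $J=\R$. In the surface case let $\mathcal K=\ell^2(\Z)$, let $L$ be the Laplacian on $\Z$, and let $o=\delta_0$ and $J=\R\setminus[-c_d,c_d]$. Denote by $\pi_o$ the projection onto $o$. For a bounded real $V$ on $\Z^d$ put
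\[
H(V)=\Delta\otimes I+I\otimes L+V\otimes\pi_o\quad\text{on }\ell^2(\Z^d)\otimes\mathcal K .
\]
Fix a smooth $\rho:\R\to[0,1]$ which is positive exactly on $J$. Let $\mu(V)$ be the spectral measure of $H(V)$ for the vector $\rho(H(V))(\delta_0\otimes o)$. The norm of a measure is its total variation.

\begin{lemma}\label{cyc}
If $\mu(V(\cdot+n))$ is absolutely continuous for all $n\in\Z^d$, then the spectrum of $H(V)$ in $J$ is purely absolutely continuous.
\end{lemma}

\begin{proof}
This is clear on the invariant subspace generated by the vectors $\delta_n\otimes o$. In the bulk case that is the whole space. In the surface case $H(V)=H(0)$ on its orthogonal complement, and $\|H(0)\|=c_d$.
\end{proof}

We call $(Q,k)$ \emph{admissible} if $Q$ is an odd prime, $k\in\Z^d$, and $Q\nmid k_i\pm k_j$ whenever $i\neq j$. Fix such a pair. For a prime $q>Q$ put
\[
\alpha_q=\frac{\lceil q/Q\rceil}{q},\qquad \hbar=\alpha_q-\frac1Q\in\Big(0,\frac1q\Big).
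\]
For a real function $w$ on $\T$, let $\mu_q(w)$ and $\mu_\infty(w)$ be the measures $\mu(V)$ for $V(n)=w(\alpha_q\,k\cdot n)$ and $V(n)=w(k\cdot n/Q)$ respectively.

\begin{theorem}\label{cont}
Let $d\ge2$ and let $w(y)=\sum_{|r|\leq D}\hat w_re^{2\pi iry}$ be a real trigonometric polynomial whose degree $D$ is zero or not divisible by $Q$. Then $\mu_\infty(w)$ is absolutely continuous. If $q\to\infty$ along a sequence of primes, and $w_q\to w$ are real trigonometric polynomials of bounded degree, then
\[
\|\mu_q(w_q)-\mu_\infty(w)\|\to0.
\]
\end{theorem}

\begin{remark}\label{unif}
Let $\mathcal W$ be a compact set of such $w$, of bounded degree. If $w^{(n)}\to w$ in $\mathcal W$, choose $q_n\uparrow\infty$ with $\|\mu_{q_n}(w^{(n)})-\mu_\infty(w^{(n)})\|\to0$. The theorem then gives $\mu_\infty(w^{(n)})\to\mu_\infty(w)$. Thus $\mu_\infty$ is norm continuous on $\mathcal W$, and by compactness $\mu_q\to\mu_\infty$ uniformly on $\mathcal W$.
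\end{remark}

We now rewrite these measures. Let $\B=(\R/2\pi\Z)^d$, with normalized measure $dp$. Let $\Z_Q=\Z/Q\Z$, $\mathcal H=\ell^2(\Z_Q)\otimes\mathcal K$ and $\iota=\delta_0\otimes o\in\mathcal H$. A \emph{symbol} is a smooth function on $\B\times\T$ whose values are bounded operators on $\mathcal H$. The basic one is
\[
(h(p,y)\psi)_l=\sum_{j=1}^d\big(e^{ip_j}\psi_{l+k_j}+e^{-ip_j}\psi_{l-k_j}\big)+L\psi_l+w(y+l/Q)\pi_o\psi_l .
\]
For a symbol $a(p,y)=\sum_{n\in\Z^d}a_n(y)e^{in\cdot p}$ we define an operator on $\ell^2(\Z_{qQ})\otimes\mathcal H$, depending on $p$, by
\[
(\Op(a)\psi)_\ell=\sum_{n\in\Z^d}e^{in\cdot p}a_n(\hbar\ell)\psi_{\ell+k\cdot n}.
\]
This makes sense because $\hbar qQ\in\Z$. Let $M=M(p)=\Op(h)$, where $h$ is formed with $w_q$, and let $\delta=\delta_0\otimes\iota$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ at fixed $p$, and $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle_2$ in $L^2(dp)$.

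The isometry $\psi\mapsto\sum_ne^{-in\cdot p}\,\delta_{k\cdot n}\otimes\delta_{k\cdot n}\otimes\psi_n$ intertwines $H(V)$, for $V(n)=w_q(\alpha_qk\cdot n)$, with $\int^\oplus M(p)\,dp$. Hence $\mu_q(w_q)$ is the spectral measure of the latter operator for the vector $\rho(M)\delta$. In the same way $\mu_\infty(w)$ is the spectral measure of $\int^\oplus h(p,0)\,dp$ for $\rho(h(p,0))\iota$.

The potential term of $M$ has rank at most $N=qQ^2$. So in both cases the spectrum of $M(p)$ in $J$ consists of at most $N$ eigenvalues, counted with multiplicity. Writing $\partial_j=\partial/\partial p_j$, we have
\begin{equation}\label{size}
N\hbar\leq Q^2,\qquad\|\partial_jM\|\leq2,\qquad\|\partial_j^2M\|\leq2 .
\end{equation}
From now on $\nabla$ is the gradient in $p$, a subscript $\xi$ denotes the derivative $k\cdot\nabla$, and a subscript $y$ denotes $\partial/\partial y$.

\begin{lemma}\label{calc}
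Uniformly in $p$ and for $a,a'$ in bounded sets of symbols, $\Op(a)=O(1)$, $\partial_j\Op(a)=\Op(\partial_ja)$, $\Op(a)^*=\Op(a^*)+O(\hbar)$, and
\begin{equation}\label{prod}
\Op(a)\Op(a')=\Op(aa'-i\hbar\,a_\xi a'_y)+O(\hbar^2).
\end{equation}
For every continuous function $\chi$, as $q\to\infty$,
\begin{equation}\label{lim}
\langle\Op(a')\delta,\chi(M)\Op(a)\delta\rangle_2\to\int\langle a'(p,0)\iota,\chi(h(p,0))a(p,0)\iota\rangle\,dp .
\end{equation}
On the left, $a$ and $a'$ may be replaced by symbols converging to them in $C^\infty$.
\end{lemma}

\begin{proof}
We have $\|\Op(a)\|\leq\sum_n\sup_y\|a_n(y)\|$. The formulas for products and adjoints follow by Taylor expansion of terms such as $a'_{n'}(\hbar\ell+\hbar k\cdot n)$. They reduce \eqref{lim}, for polynomial $\chi$, to the identity $\langle\delta,\Op(a)\delta\rangle_2=\int\langle\iota,a(p,0)\iota\rangle dp$. A general $\chi$ is a locally uniform limit of polynomials.
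\end{proof}

\section{The classical trajectories}

In this section $h$ is formed with $w$. Where an eigenvalue of $h(p,y)$ in $J$ is simple, we denote it by $\cE(p,y)$ and its projection by $\Pi(p,y)$. Both are locally analytic. For $(p,E)\in\B\times J$ let
\[
\Gamma(p,E)=\{(\xi,y)\in(\R/2\pi\Z)\times\T:\ E\in\sigma(h(p+\xi k,y))\}.
\]

\begin{definition}
The pair $(p,E)$ is \emph{regular} if at each point of $\Gamma(p,E)$ the eigenvalue $E$ is simple and $(\cE_\xi,\cE_y)\neq0$, and if $\cE_\xi\neq0$ at those points where $y=0$.
\end{definition}

The regular pairs form an open set which is invariant under $p\mapsto p+\xi k$. Put
\[
\Omega=\{(p,y,E):\ (p,E)\text{ is regular and }E\in\sigma(h(p,y))\}.
\]
This is a manifold with local coordinates $(p,y)$. It carries the flow $\Phi_s$ given by
\begin{equation}\label{flow}
\dot p=-\cE_y\,k,\qquad\dot y=\cE_\xi .
\end{equation}
Each orbit runs periodically through a component of a smooth compact curve $\Gamma(p,E)$. The displacement in $\R^d$ and the mean velocity are
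\[
X_s=\int_0^s(\nabla\cE)\circ\Phi_{s'}\,ds',\qquad Y_s=X_s/s,\qquad Y_0=\nabla\cE .
\]
The average $Y_\infty$ over one period is smooth on $\Omega$, and $Y_s=Y_\infty+O(1/|s|)$ on compact sets.

\begin{theorem}\label{noloop}
For almost every $p$ and every eigenvalue $E\in J$ of $h(p,0)$, we have $(p,0,E)\in\Omega$ and $X_s(p,0,E)\neq0$ for all $s\neq0$.
\end{theorem}

For the proof we describe $\Gamma(p,E)$ algebraically. Put $z_j=e^{ip_j}$, $u=e^{2\pi iy}$ and $\omega=e^{2\pi i/Q}$. The Fourier transform on $\Z_Q$ turns the first sum in $h$ into the diagonal matrix with entries
\[
\varepsilon_l=\sum_j\big(z_j\omega^{k_jl}+z_j^{-1}\omega^{-k_jl}\big),
\]
and turns multiplication by $\omega^l$ into a cyclic permutation matrix $\mathsf C$. In the surface case we also eliminate the sites off the hyperplane, as in \cite{KP,Liu}. For $E\in J$ we find that $\ker(h-E)$ is isomorphic to the kernel of the $Q\times Q$ matrix
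\[
B=\operatorname{diag}(\gamma_l)+\sum_{|r|\le D}\hat w_ru^r\mathsf C^r .
\]
Here $\gamma_l=\varepsilon_l-E$ in the bulk case and $\gamma_l=\langle o,(L+\varepsilon_l-E)^{-1}o\rangle^{-1}$ in the surface case. Thus, respectively,
\begin{equation}\label{gam}
\gamma_l^2=(\varepsilon_l-E)^2\qquad\text{or}\qquad\gamma_l^2=(\varepsilon_l-E)^2-4 .
\end{equation}
We now allow complex $z_j,u\in\C^*$ and $E\in\C$, and arbitrary solutions $\gamma_l$ of \eqref{gam}. The product of $\det B$ over the $2^Q$ choices of signs is a polynomial $P$ in $z_j^{\pm1}$, $u^{\pm1}$ and $E$.

The numbers $|k_j|$ are distinct. The vectors of $\R^d$ with three coordinates of equal modulus form a finite union of subspaces of codimension two, none of which contains $k$. Since $d\geq2$, we can fix $k'\in\Z^d$, not parallel to $k$, such that the plane spanned by $k$ and $k'$ contains no nonzero vector of this union. We substitute
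\begin{equation}\label{subst}
z_j=z_j^0\,\zeta^{k_j'}x^{k_j},\qquad x=e^{i\xi}.
\end{equation}
As $x\to0$ or $x\to\infty$, a single monomial dominates every $\varepsilon_l$. Hence, after multiplication by a monomial, \emph{$P$ is a monic polynomial in $x$ whose constant term never vanishes}.

\begin{lemma}\label{inf}
There is $c>0$ such that the following holds for $(z^0,E)$ in a compact subset of $(\C^*)^d\times\C$, for large $\zeta>0$, uniformly in $x,u\in\C^*$ and in the solutions of \eqref{gam}.

{\rm(i)} $\dim\ker B\leq1$.

{\rm(ii)} If $\det B=0$, then one of the numbers
\begin{equation}\label{alt}
-\Big(\frac{Z_2}{Z_1}\Big)^Q,\qquad\pm\frac{Z_1^Q+Z_2^Q}{Z_3^Q}
\end{equation}
equals $1+O(\zeta^{-c})$, where $Z_1=z_i^{\pm1}$, $Z_2=z_j^{\pm1}$ and $Z_3=\hat w_{\pm D}u^{\pm D}$ for some $i\ne j$ and some signs. If $D=0$, the first number does.
\end{lemma}

\begin{proof}
For each $j$ keep one of $z_j,z_j^{-1}$ of modulus at least $1$. Let $Z_1$ and $Z_2$ be the largest and second largest of these $d$ numbers, and let $\kappa_1=\pm k_i$ and $\kappa_2=\pm k_j$ be their exponents in $x$. The vector $(\log|z_j|)_j$ equals $k'\log\zeta+k\log|x|+O(1)$. By the choice of $k'$ there is $c_0>0$ such that $|Z_1|\geq\zeta^{c_0}$ and all other monomials in $\varepsilon_l$, apart from $Z_2$, are $O(|Z_1|^{1-c_0})$. Choose the sign in $Z_3$ so that $|u^{\pm D}|\geq1$, and put $Z_3=0$ if $D=0$. Let $\Lambda=\max(|Z_1|,|Z_3|)$. We have $\gamma_l=\pm\varepsilon_l+O(1)$, with a sign that may depend on $l$. After decreasing $c_0$,
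\[
B=\operatorname{diag}\big(\pm(Z_1\omega^{\kappa_1l}+Z_2\omega^{\kappa_2l})\big)+Z_3\mathsf C^{\pm D}+O(\Lambda^{1-c_0}).
\]

Consider a matrix of the form of the main term, with any $(Z_1,Z_2,Z_3)\neq0$. If $Z_3\ne0$, a vector in its kernel is determined by one coordinate, because $\mathsf C^{\pm D}$ is a $Q$-cycle. If $Z_3=0$, at most one diagonal entry vanishes, because $Q\nmid\kappa_1-\kappa_2$. So every limit point of $B/\Lambda$ has rank at least $Q-1$. This proves (i).

For the same reasons, and since $Q$ is odd,
\[
\det B=\pm(Z_1^Q+Z_2^Q)+Z_3^Q+O(\Lambda^{Q-c_0}).
\]
Let $\det B=0$. If $|Z_3|^Q\geq\Lambda^{Q-c_0/2}$, divide by $Z_3^Q$. Otherwise $\Lambda=|Z_1|$, and we divide by $Z_1^Q$. This proves (ii) with $c=c_0^2/2$.
\end{proof}

\begin{lemma}\label{reg}
Almost every $(p,E)\in\B\times J$ is regular.
\end{lemma}

\begin{proof}
Consider the set of $(z^0,E)$ such that $\dim\ker B\geq2$ for $\zeta=1$ and some $x,u,\gamma_l$. It is constructible by Chevalley's theorem. By Lemma \ref{inf}(i), with a large $\zeta$ absorbed into $z^0$, it misses a nonempty open set. So it lies in an algebraic hypersurface, and meets $\B\times J$ in a null set. For each $p$, the conditions on the derivatives of simple eigenvalues fail only for a null set of $E$, by Sard's theorem.
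\end{proof}

\begin{lemma}\label{null}
Let $\mathcal N\subset\B\times J$ be a Borel null set invariant under $p\mapsto p+\xi k$. For almost every $p$, no eigenvalue $E$ of $h(p,0)$ satisfies $(p,E)\in\mathcal N$. In particular $\mu_\infty(w)$ is absolutely continuous.
\end{lemma}

\begin{proof}
For almost every $p$ the section $\mathcal N_p$ is null. By Rellich's theorem, the eigenvalues of $h(p+\xi k,0)$ in $J$ are locally given by analytic functions of $\xi$. None is constant, since $P$ is a nonzero polynomial in $x$. So they lie in $\mathcal N_p$ only for a null set of $\xi$, and Fubini's theorem applies. For the last claim take $\mathcal N=\B\times\mathcal N_0$ with $\mathcal N_0\subset J$ null.
\end{proof}

{\bf The proof of Theorem \ref{noloop}}
\begin{proof}
\emph{Step 1: the action.} By an arc we mean a piece of trajectory on $\Gamma(p,E)$, of positive duration, with both ends on $y=0$. By \eqref{flow}, $k\cdot X_s$ is the increment of $y$. So if $X_s(p,0,E)=0$ for some $s\ne0$, then $\Gamma(p,E)$ has an arc of zero displacement. By Lemmas \ref{reg} and \ref{null}, it is enough to show that this happens only for a null set of regular pairs.

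Over a small ball $U$ of regular pairs the arcs form countably many real analytic families, since $\Gamma(p,E)$ crosses $y=0$ transversally. Take one family, with duration $\tau(p,E)>0$ and displacement $X(p,E)$. By analyticity we only have to exclude $X\equiv0$. Lift the arcs to $\R^2$ and put $S(p,E)=\int\xi\,dy$. Let a prime denote the derivative in any of the parameters. Since $y$ is fixed at the ends and $\cE(p+\xi k,y)=E$,
\[
S'=\int(\xi'\,dy-y'\,d\xi)=\int(\cE_\xi\xi'+\cE_yy')\,ds=\tau E'-X\cdot p'.
\]
Assume $X\equiv0$. Then $S$ is a strictly increasing function $S(E)$ of $E$ alone.

\emph{Step 2: analytic continuation.} Let $(p^0,E^0)$ be the center of $U$ and use \eqref{subst} with $z_j^0=e^{ip_j^0}$. The momentum $p^0+\vartheta k'$ corresponds to $\zeta=e^{i\vartheta}$. Let $\mathcal D(\zeta,E,u)$ be $u-1$ times the discriminant in $x$ of the square-free part of $P$. For $(\zeta,E)$ outside an algebraic curve $\Sigma\subset\C^*\times\C$, the distinct zeros of $\mathcal D$ in $\C^*$ are constant in number and move holomorphically.

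By a contour we mean a rectifiable path in $\C^*$ from $u=1$ to $u=1$, whose interior avoids these zeros, together with a continuous choice of $\xi$ along it such that $P=0$. The roots $x$ stay locally away from $0$ and $\infty$. Hence $\int\xi\,dy$ is unchanged by deformations of the contour, and it is locally holomorphic in $(\zeta,E)\notin\Sigma$ when the path is kept fixed. By letting the zeros push the path, we can continue this integral along any curve in the complement of $\Sigma$.

Our real arc lies in the smooth complex curve $\{\cE=E\}$, on which $P=0$ and $y$ is not constant. A small deformation inside this curve makes it a contour. The resulting holomorphic function equals $S(E)$ for real $\vartheta$ and $E$. So it does not depend on $\zeta$, and it remains equal to $S(E)$ under continuation in $\zeta$.

We continue it to large positive $\zeta$. Hardt's theorem \cite[Theorem 9.3.2]{BCR} says that a semialgebraic family of sets, with finitely many marked subsets, is semialgebraically trivial over each piece of a finite semialgebraic partition of the parameter space. Apply it to $\C^*$, with the zeros of $\mathcal D$ and the point $1$ marked, and with real parameters $(\zeta,E)$. We obtain $E_1<E_2$ near $E^0$ and $\zeta_0>0$ such that $[\zeta_0,\infty)\times[E_1,E_2]$ misses $\Sigma$ and lies in one piece. Join a point $e^{i\vartheta}$ near $1$ to $\zeta_0$ by a curve along which $(\zeta,E_1)\notin\Sigma$. After decreasing $E_2$, this curve works for all $E\in[E_1,E_2]$. Transport the contour to $(\zeta_0,E_1)$, make it polygonal, and extend it by the trivialization. This yields continuous semialgebraic functions
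\[
x,u:[\zeta_0,\infty)\times\mathcal R\to\C^*,\qquad\mathcal R=[E_1,E_2]\times[0,1],
\]
which for each $(\zeta,E)$ describe a contour with $\int\xi\,dy=S(E)$. (A continuous root of a monic polynomial with semialgebraic coefficients is semialgebraic.) Stokes' formula holds for such maps \cite{OS}, and $dy=0$ on the two sides of $\mathcal R$ formed by the endpoints. Therefore
\begin{equation}\label{stokes}
0<S(E_2)-S(E_1)\leq\int_{\mathcal R}|d\xi\wedge dy|\qquad\text{for every }\zeta\geq\zeta_0 .
\end{equation}

\emph{Step 3: the area.} A semialgebraic function of $\zeta$ grows at most polynomially. Applying this to the maxima of $|x|^{\pm1}$ and $|u|^{\pm1}$ over $\mathcal R$, we get $|\Im\xi|+|\Im y|\leq C\log\zeta$ for large $\zeta$. Divide $\mathcal R$ into semialgebraic pieces according to which of the finitely many numbers \eqref{alt} is closest to $1$. On each piece let $\eta$ be the principal logarithm of that number. By Lemma \ref{inf}(ii), $\eta=O(\zeta^{-c})$.

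At fixed $\zeta$, the monomials $Z_1,Z_2$ depend only on $\xi$, and $Z_3$ only on $y$. For a number of the first kind in \eqref{alt}, $d\eta=iQ(\kappa_2-\kappa_1)d\xi$. For one of the second kind, $d\xi\wedge d\eta=\pm2\pi iDQ\,d\xi\wedge dy$. So $d\xi\wedge dy$ is a fixed multiple of $d\eta\wedge dy$ or of $d\xi\wedge d\eta$. The integral over the piece is thus bounded by a constant times four integrals $\int|df_1\wedge df_2|$. Here $f_1$ is the real or imaginary part of $\eta$, and $f_2$ is the real or imaginary part of $\xi$ or $y$.

Regard $\Re\xi$ and $\Re y$ modulo their periods. Then the image of $(f_1,f_2)$ has area $O(\zeta^{-c}\log\zeta)$. The fibers of $(f_1,f_2)$, for all $\zeta$, belong to one semialgebraic family, so they have a bounded number of isolated points, again by Hardt's theorem. By the area formula, the right side of \eqref{stokes} is $O(\zeta^{-c}\log\zeta)$. Letting $\zeta\to\infty$ gives a contradiction.
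\end{proof}

\section{Propagation for times of order $1/\hbar$}

For $f\in C_c^\infty(\Omega)$ define a symbol and a vector by
\[
a_f(p,y)=\sum_{E}f(p,y,E)\,\Pi(p,y,E),\qquad\psi_f=\Op(a_f)\delta ,
\]
where the sum runs over the points of $\Omega$ above $(p,y)$. By Lemma \ref{calc}, $\psi_f$ and $\nabla\psi_f$ are bounded uniformly in $p$ and $q$.

Recall that $M$ is built from $w_q$. Simple isolated eigenvalues and their projections depend smoothly on the coefficients of $w$. So for large $q$ the coordinates $(p,y)$ identify any compact part of $\Omega$ with the corresponding set for $w_q$. In formulas involving $M$, we form $\cE$, $\Pi$, $a_f$, and $\Phi_s,Y_s$ for finite $s$, with $w_q$. They converge in $C^\infty$ to the objects of \S3, on compact sets and for bounded $s$. Therefore all estimates below are uniform in large $q$.

The quantum mean velocity is
\[
W_t=\frac1t\int_0^te^{it'M}(\nabla M)e^{-it'M}dt' ,
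\]
and Duhamel's formula reads
\begin{equation}\label{duh}
\nabla e^{-itM}=-it\,e^{-itM}W_t .
\end{equation}

\begin{lemma}\label{egorov}
Fix $K>0$. Uniformly in $p$, in $0<|t|\leq K/\hbar$, and in $f$ from a bounded subset of $C_c^\infty(\Omega)$,
\begin{align}
e^{itM}\Op(a_f)e^{-itM}&=\Op(a_{f\circ\Phi_{\hbar t}})+O(\hbar),\label{eg1}\\
W_t\Op(a_f)&=\Op(a_{fY_{\hbar t}})+O(1/|t|).\label{eg2}
\end{align}
\end{lemma}

This is a form of Egorov's theorem for an isolated band; compare \cite{PST}. A proof is included in the Appendix.

Put $\beta(y)=\sin2\pi y$. Its derivative $\dot\beta$ along the flow does not vanish on $\Omega\cap\{y=0\}$. For a vector $\psi=\psi(p)$ let
\[
\mathcal I(\psi)=\sup_p\ \hbar^{-1}\sum_{n\in\Z}\big\|1_{[n\hbar,(n+1)\hbar)}(M(p))\psi(p)\big\|^4 .
\]

\begin{lemma}\label{decay}
Let $f\in C_c^\infty(\Omega)$.

{\rm(i)} If $Y_s\neq0$ on $\operatorname{supp}f$ for all $|s|\leq K$, then
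\[
|\langle\psi_f,e^{-itM}\psi_f\rangle_2|\leq\frac{C_{f,K}}{1+|t|}\qquad\text{for }|t|\leq K/\hbar .
\]

{\rm(ii)} If $\dot\beta\neq0$ on $\operatorname{supp}f$, then $\mathcal I(\psi_f)\leq C_f$.
\end{lemma}

\begin{proof}
Write $s=\hbar t$.

(i) Let $F=fY_s/|Y_s|^2$, with the Euclidean norm, and define $\psi_F$ componentwise. By \eqref{eg2}, $\psi_f=W_t\cdot\psi_F+O(1/|t|)$. By \eqref{duh},
\[
\langle\psi_f,e^{-itM}\psi_f\rangle_2=\frac it\langle\psi_f,(\nabla e^{-itM})\cdot\psi_F\rangle_2+O(1/|t|).
\]
Integration by parts in $p$ shows that the last inner product is bounded.

(ii) There is $c_1\in(0,1]$ such that the functions $G=sf/(\beta\circ\Phi_s-\beta)$, $0<|s|\leq c_1$, form a bounded subset of $C_c^\infty(\Omega)$. Since $\Op(\beta)\delta=0$, \eqref{prod} shows that $\Op(\beta)\psi_f$ and $\psi_{\beta G}$ are $O(\hbar)$. Using \eqref{eg1} twice,
\[
e^{itM}\Op(\beta)e^{-itM}\psi_G=\psi_{(\beta\circ\Phi_s)G}+O(\hbar)=s\psi_f+O(\hbar).
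\]
Hence, for every $p$,
\[
s\langle\psi_f,e^{-itM}\psi_f\rangle=\langle\Op(\beta)\psi_f,e^{-itM}\psi_G\rangle+O(\hbar)=O(\hbar).
\]
So the spectral measure $\nu$ of $M(p)$ for $\psi_f(p)$ satisfies $|\hat\nu(t)|\leq C/(1+|t|)$ for $|t|\leq T_1=c_1/\hbar$. Now
\[
C\geq\int_{-T_1}^{T_1}\Big(1-\frac{|t|}{T_1}\Big)|\hat\nu(t)|^2dt
=T_1\iint\Big(\frac{\sin(T_1(E-E')/2)}{T_1(E-E')/2}\Big)^2d\nu(E)d\nu(E'),
\]
and the last integrand is at least $1/2$ when $|E-E'|\leq\hbar$.
\end{proof}

\section{The spectral measures}

Lemma \ref{decay}(i) controls $\mu_q$ down to the energy scale $\hbar/K$. To handle smaller scales we use the fact that there are only $O(1/\hbar)$ bands. Let $E_r$ be the eigenvalues of $M(p)$ in $J$, with orthonormal eigenvectors $\phi_r$. Fix $j$ and put $V_{rr'}=\langle\phi_r,(\partial_jM)\phi_{r'}\rangle$. The next lemma is a version of the $f$-sum rule of solid state physics.

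\begin{lemma}\label{sumrule}
$\displaystyle\int\sum_{E_r>E_{r'}}\frac{|V_{rr'}|^2}{E_r-E_{r'}}\,dp\leq2N^2$.
\end{lemma}

\begin{proof}
For $1\le n\leq N$ let $F_n(p)$ be the supremum of $\operatorname{tr}(\mathsf PM(p))$ over orthogonal projections $\mathsf P$ of rank $n$. By \eqref{size}, $F_n+np_j^2$ is convex in $p_j$. So $\partial_j^2F_n+2n$ is a positive measure on $\B$, and its mass is $2n$.

Consider the open set of $p$ where the spectrum above some gap consists of exactly $n$ eigenvalues. There $F_n$ is their sum, and second order perturbation theory gives
\[
\partial_j^2F_n+2n\geq2\sum\frac{|V_{rr'}|^2}{E_r-E_{r'}},
\]
with $E_r$ above the gap and $E_{r'}$ below it. (The spectrum outside $J$ contributes a nonnegative term.) The integral of this sum over the open set is therefore at most $n$. The same holds for $-M$. Every pair $E_r>E_{r'}$ occurs for some $n\le N$, for $M$ or for $-M$. Now sum over $n$.
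\end{proof}

\begin{lemma}\label{key}
Let $K\geq1$ and $T=K/\hbar$. Let $g$ be a Schwartz function with $|g'|\leq C_0$ and $|g|\leq C_0/T$. If $\psi(p)$ and $\psi'(p)$ lie in the range of $1_J(M(p))$, then
\[
\big|\big\langle\psi,\big(g'(M)W_{T,j}-\partial_j(g(M))\big)\psi'\big\rangle_2\big|\leq CK^{-1/2}\big(\mathcal I(\psi)\mathcal I(\psi')\big)^{1/4},
\]
where $C$ depends only on $C_0$ and $Q$.
\end{lemma}

\begin{proof}
The $(r,r')$ matrix elements of the two operators are
\[
g'(E_r)\frac{e^{iT(E_r-E_{r'})}-1}{iT(E_r-E_{r'})}V_{rr'}\qquad\text{and}\qquad\frac{g(E_r)-g(E_{r'})}{E_r-E_{r'}}V_{rr'} .
\]
The second formula follows from \eqref{duh} by Fourier inversion. When $E_r=E_{r'}$ both equal $g'(E_r)V_{rr'}$ and cancel. Otherwise put $x_{rr'}=|E_r-E_{r'}|/\hbar$. Both are then bounded by $C_0|V_{rr'}|\min(1,2/(Kx_{rr'}))$. For $x>0$,
\[
\min\Big(1,\frac2{Kx}\Big)^2\leq\frac8K\cdot\frac{1+1/x}{1+x^2}.
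\]
By the Cauchy--Schwarz inequality, the quantity to be estimated is at most
\[
\frac{C}{\sqrt K}\Big(\int\sum_{E_r\ne E_{r'}}|V_{rr'}|^2\Big(1+\frac1{x_{rr'}}\Big)dp\Big)^{1/2}\Big(\sup_p\sum_{r,r'}\frac{|\langle\phi_r,\psi\rangle|^2|\langle\phi_{r'},\psi'\rangle|^2}{1+x_{rr'}^2}\Big)^{1/2}.
\]
By \eqref{size} and Lemma \ref{sumrule}, the integral is at most $4N+4\hbar N^2\leq C/\hbar$. In the last sum we group the eigenvalues into intervals of length $\hbar$. Young's inequality then bounds it by $C\hbar(\mathcal I(\psi)\mathcal I(\psi'))^{1/2}$.
\end{proof}

{\bf The proof of Theorem \ref{cont}}
\begin{proof}
The first claim is in Lemma \ref{null}. Write $\mu_q=\mu_q(w_q)$ and $\mu_\infty=\mu_\infty(w)$, and let $\epsilon>0$.

Call an open set $\Omega'\subset\Omega$ \emph{full} if, for almost every $p$, it contains $(p,0,E)$ for all eigenvalues $E\in J$ of $h(p,0)$. By Theorem \ref{noloop} and the definition of regularity, the sets
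\[
\Omega_K=\{Y_s\neq0\text{ for all }|s|\leq K\},\qquad\Omega_*=\{Y_\infty\neq0,\ \dot\beta\neq0\}
\]
are full. If $\Omega'$ is full, there is $f\in C_c^\infty(\Omega')$ with $0\leq f\leq1$ and
\begin{equation}\label{approx}
\lim_{q\to\infty}\|\rho(M)\delta-\psi_f\|_2=\|(\rho(h)-a_f)(\cdot,0)\iota\|_2<\epsilon .
\end{equation}
Indeed, the equality is \eqref{lim}. For the inequality, multiply $\rho(E)$ by cutoffs increasing to $1_{\Omega'}$ and use dominated convergence.

Fix an even Schwartz probability density $\varphi$ with Fourier transform supported in $[-1,1]$. For $K\geq1$ and $T=K/\hbar$ put $\varphi_T(E)=T\varphi(TE)$.

\emph{Step 1: for every fixed $K$,}
\begin{equation}\label{coarse}
\|\mu_q*\varphi_T-\mu_\infty\|\to0 .
\end{equation}
Choose $f\in C_c^\infty(\Omega_K)$ as in \eqref{approx}. Let $\nu_q$ and $\nu$ be the spectral measures of $\psi_f$ and $a_f(\cdot,0)\iota$ for the two direct integrals. They differ from $\mu_q$ and $\mu_\infty$ by at most $2\epsilon+o(1)$ in norm. By \eqref{lim}, the Fourier transform of $\nu_q*\varphi_T$ converges pointwise to $\hat\nu$. By Lemma \ref{decay}(i) it is bounded by $C/(1+|t|)$ on the whole line. Hence $\nu_q*\varphi_T\to\nu$ in $L^2$. These densities are nonnegative and their masses converge to that of $\nu$, so they also converge in $L^1$. As $\epsilon$ is arbitrary, \eqref{coarse} follows.

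\emph{Step 2:}
\begin{equation}\label{fine}
\lim_{K\to\infty}\limsup_{q\to\infty}\|\mu_q-\mu_q*\varphi_T\|=0 .
\end{equation}
This time choose $f\in C_c^\infty(\Omega_*)$ as in \eqref{approx}, and let $F=fY_\infty/|Y_\infty|^2$. These functions do not depend on $K$. By \eqref{eg2}, \eqref{lim} and $Y_K=Y_\infty+O(1/K)$,
\[
\|W_T\cdot\psi_F-\psi_f\|_2\leq C_f/K+o(1).
\]
Take $\chi\in C_c^\infty(J)$ with $0\le\chi\le1$ and $\chi(E)=1$ on $\operatorname{supp}f$. Put $\psi=\chi(M)\psi_f$ and $\psi'=\chi(M)\psi_F$. By \eqref{lim} these differ from $\psi_f$ and $\psi_F$ by $o(1)$ in $\|\cdot\|_2$. By \eqref{duh} their gradients are bounded. By Lemma \ref{decay}(ii), $\mathcal I(\psi)$ and $\mathcal I(\psi'_j)$ are at most $C_f$.

Let $\phi\in C_c^\infty(\R)$ be any function with $|\phi|\leq1$. Then $\phi-\phi*\varphi_T=g'$, where
\[
g(E)=\int\varphi_T(E')\int_{E-E'}^E\phi(E'')\,dE''dE',\qquad|g'|\leq2,\quad|g|\leq C/T .
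\]
Uniformly in $\phi$,
\begin{align*}
\Big|\int\phi\,d(\mu_q-\mu_q*\varphi_T)\Big|&=|\langle\rho(M)\delta,g'(M)\rho(M)\delta\rangle_2|\\
&\leq|\langle\psi,g'(M)W_T\cdot\psi'\rangle_2|+4\epsilon+C_f/K+o(1)\\
&\leq|\langle\psi,\nabla(g(M))\cdot\psi'\rangle_2|+4\epsilon+C_fK^{-1/2}+o(1).
\end{align*}
The last line uses Lemma \ref{key}. After an integration by parts in $p$, the remaining inner product is at most $C_f\|g\|_\infty=o(1)$. We take the supremum over $\phi$, and let $q\to\infty$, then $K\to\infty$, then $\epsilon\to0$. This proves \eqref{fine}, which together with \eqref{coarse} gives the theorem.
\end{proof}

\section{Construction of the frequencies}

Write $\mu(v,A)$ for $\mu(V)$ with $V(n)=v(An)$. Every estimate on these measures is imposed in the bulk and surface cases simultaneously.

{\bf The proof of Theorems \ref{main1} and \ref{main2}}
\begin{proof}
Let $\mathcal V_s$, $s=1,2,\dots$, be the compact set of real trigonometric polynomials on $\T^b$ with frequencies $|r|\leq s$ and $\|v\|_\infty\leq s$. Enumerate the nonzero integer $b\times d$ matrices as $K_1,K_2,\dots$. We say that $A$ has \emph{level $s$} if
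\[
A=mk^{\top}/Q\pmod1,
\]
where $(Q,k)$ is admissible, $m\in\Z^b$, and $Q\nmid r\cdot m$ for $0<|r|\leq s$.

Matrices of level $1$ are dense. To see this, choose $m,k$ such that the numbers $m_i$, the numbers $k_i\pm k_j$ with $i\ne j$, and $m^\top K_sk$ for $s\leq s_0$ are all nonzero. By Weyl's criterion the closed curves $\alpha\mapsto\alpha mk^\top$ become equidistributed as $s_0\to\infty$. If $Q$ is a large prime, their points with $\alpha=1/Q,\dots,(Q-1)/Q$ have level $1$.

Let $A_s=mk^\top/Q$ have level $s$ and let $U_s$ be a closed ball centered at $A_s$. A nonzero polynomial cannot vanish on a coset of $Q\Z^{b+d}$. So, changing $m$ and $k$ modulo $Q$, we may assume
\[
m^\top K_sk\neq0,\qquad r\cdot m\neq0\quad\text{for }0<|r|\leq s+1 .
\]
Set $A_{s+1}=\alpha_qmk^\top=m(\lceil q/Q\rceil k)^\top/q$. For all large primes $q$ this matrix has level $s+1$, lies in the interior of $U_s$, and does not satisfy the integer relation given by $K_s$. For $v\in\mathcal V_s$, the degree of $w(y)=v(my)$ is zero or not divisible by $Q$. Moreover $\mu(v,A_s)=\mu_\infty(w)$ and $\mu(v,A_{s+1})=\mu_q(w)$. By Theorem \ref{cont} and Remark \ref{unif}, $\mu(v,A_s)$ is absolutely continuous, and for large $q$
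\begin{equation}\label{cauchy}
\sup_{v\in\mathcal V_s}\|\mu(v,A_{s+1})-\mu(v,A_s)\|\leq2^{-s}.
\end{equation}
Choose a closed ball $U_{s+1}\subset U_s$ centered at $A_{s+1}$, of radius at most $2^{-s}$, in which the relation given by $K_s$ never holds.

Starting from any $A_1$ of level $1$ and any $U_1$, we obtain a rationally independent limit $A\in U_1$. Let $\mathcal A$ be the set of all such limits. At each step we can choose between two primes $q$ with disjoint balls, so $\mathcal A\cap U_1$ is uncountable.

Let $v$ be a real trigonometric polynomial. By \eqref{cauchy}, the measures $\mu(v,A_s)$ converge in norm to an absolutely continuous measure. They converge weakly to $\mu(v,A)$, because the operators converge strongly. So $\mu(v,A)$ is absolutely continuous. This applies to $v(\cdot+\theta+An)$ for every $\theta$ and $n$, and Lemma \ref{cyc} completes the proof.
\end{proof}

{\bf The proof of Theorem \ref{main3}}
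\begin{proof}
Fix an admissible $(Q,k)$, a vector $m\notin Q\Z^b$ and an integer $s\ge1$. Let $\mathcal O$ be the set of $v\in\mathcal F$ for which some prime $q>s+Q+2|k|$ satisfies
\[
\|\mu_q(w)-\mu_\infty(w)\|<2^{-s}\quad\text{for all }w(y)=\lambda v(\theta+my),\ |\lambda|\leq s,\ \theta\in\T^b .
\]
The measure $\mu_\infty(w)$ depends only on the values $w(l/Q)$, and these are interpolated by a trigonometric polynomial of degree less than $Q/2$. By Remark \ref{unif}, $\mu_\infty$ is norm continuous on $C(\T)$. So is $\mu_q$, since $(q,k)$ is admissible. Hence $\mathcal O$ is open.

Given a trigonometric polynomial, add to it a small nonzero multiple of $\cos2\pi r\cdot\theta$, with $r\cdot m$ large and not divisible by $Q$. Then every $w$ above has degree $r\cdot m$ or $0$, so the sum belongs to $\mathcal O$ by Remark \ref{unif}. Hence $\mathcal O$ is dense.

There are countably many sets $\mathcal O$. If $v$ belongs to all of them, the previous construction can be carried out with $\{\lambda v(\theta+\cdot):|\lambda|\leq s,\ \theta\in\T^b\}$ in place of $\mathcal V_s$. The measures at the points $A_s$ are absolutely continuous by the same interpolation, and we conclude as before.
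\end{proof}

\appendix
\section{The proof of Lemma \ref{egorov}}

\begin{proof}
By \eqref{prod}, for every symbol $a$,
\begin{equation}\label{comm}
i[M,\Op(a)]=\Op\big(i[h,a]+\hbar(h_\xi a_y-a_\xi h_y)\big)+O(\hbar^2).
\end{equation}
Work on one sheet of $\Omega$ and take $a=f\Pi$, which commutes with $h$. Put $R=h_\xi a_y-a_\xi h_y$ and $\Pi^\perp=I-\Pi$. If a prime denotes any first derivative, then differentiating $\Pi^2=\Pi$ and $(h-\cE)\Pi=0$ gives
\begin{equation}\label{ids}
\Pi\Pi'\Pi=\Pi^\perp\Pi'\Pi^\perp=0,\qquad h'\Pi=\cE'\Pi-(h-\cE)\Pi'\Pi .
\end{equation}
From these identities and their adjoints,
\[
\Pi h_\xi\Pi_y\Pi=-\Pi\Pi_\xi(h-\cE)\Pi_y\Pi=\Pi\Pi_\xi h_y\Pi .
\]
Hence $\Pi R\Pi=\dot f\,\Pi$, where $\dot f=\cE_\xi f_y-\cE_yf_\xi$ is the derivative along \eqref{flow}. The other three blocks of $R$ are commutators with $h$. Indeed, with the reduced resolvent $G=(h-\cE)^{-1}\Pi^\perp$,
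\[
\Pi^\perp R\Pi=[h,GR\Pi],\qquad\Pi R\Pi^\perp=-[h,\Pi RG],\qquad\Pi^\perp R\Pi^\perp=-[h,f\Pi_\xi\Pi\Pi_y].
\]
Summing over the sheets and using \eqref{comm}, we get a symbol $\tilde a_f$, linear in $f$ and its first derivatives, such that $\mathsf B(f)=\Op(a_f+\hbar\tilde a_f)$ satisfies
\[
i[M,\mathsf B(f)]=\hbar\,\mathsf B(\dot f)+O(\hbar^2).
\]
Let $f_t=f\circ\Phi_{-\hbar t}$. Then $\frac d{dt}\big(e^{itM}\mathsf B(f_t)e^{-itM}\big)=O(\hbar^2)$ for $|t|\leq K/\hbar$. Integrating, and replacing $f$ by $f\circ\Phi_{\hbar t}$, we obtain \eqref{eg1}.

By \eqref{ids}, $(\partial_jh)a_f=a_{f\partial_j\cE}-[h,a'_f]$, where $a'_f=\sum_Ef(\partial_j\Pi)\Pi$. Using \eqref{eg1} twice,
\begin{align*}
e^{itM}(\partial_jM)e^{-itM}\Op(a_f)&=e^{itM}\Op((\partial_jh)a_{f_t})e^{-itM}+O(\hbar)\\
&=\Op\big(a_{f\cdot(\partial_j\cE\circ\Phi_{\hbar t})}\big)+i\frac d{dt}\big(e^{itM}\Op(a'_{f_t})e^{-itM}\big)+O(\hbar).
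\end{align*}
Averaging over $[0,t]$ and using $\hbar\leq K/|t|$ gives \eqref{eg2}.
\end{proof}

\end{document}
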